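\documentclass{amsart}
\title[Julia sets of dimension four]{Julia sets of Hausdorff dimension four at parabolic points of H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\theoremstyle{definition}
\newtheorem{defin}{Definition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\e{{\epsilon}}

\begin{document}

\begin{abstract}
We prove that the Julia set of the H\'enon map $(x,y)\mapsto(y,y^2+1-x)$ of $\CC^2$ has Hausdorff dimension four. More generally, if an automorphism of $\CC^2$ with Jacobian one has a double fixed point, then the closure of its saddle periodic points and the set of points attracted to the fixed point both have dimension four.
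\end{abstract}

\maketitle

\section{Introduction}

In the 1980's, McMullen \cite{mc} showed that the Julia set of every exponential map has the same Hausdorff dimension as the plane. For polynomials the corresponding question turned out to be harder. It was answered by Shishikura \cite{sh}, who produced large hyperbolic sets by perturbing parabolic periodic points:

\begin{theorem}[Shishikura]\label{shish}
For a residual set of parameters $c$ in the boundary of the Mandelbrot set, the Julia set of $z^2+c$ has Hausdorff dimension two.
\end{theorem}

In two variables the role of polynomials is played by the \emph{H\'enon maps}. These are the finite compositions of automorphisms $(x,y)\mapsto(y,p(y)-bx)$, where $p$ is a polynomial of degree at least two and $b\neq0$. Let $K^+$ and $K^-$ be the sets of points with bounded forward and backward orbit. The \emph{Julia set} is $J=\partial K^+\cap\partial K^-$. It is compact and contains every saddle periodic point. The basic question about its size is the following: can $J$ have Hausdorff dimension four?

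The known results leave little room for this. By the work of Verjovsky and Wu \cite{ve-wu} and of Wolf \cite{wo}, the dimension is smaller than four when the map is hyperbolic, and also when its Jacobian does not have modulus one. On the positive side, Gorodetski \cite{go}, building on Duarte \cite{du}, showed that real area preserving H\'enon maps have hyperbolic sets of dimension arbitrarily close to two. His sets appear after the bifurcation of a parabolic point. They lie in $\RR^2$, so they give only half of the dimension we are asking for. To our knowledge no H\'enon map with $\dim_HJ=4$ has been found so far. In this paper we give an explicit one, of degree two.

Our example comes from the local theory of parabolic fixed points, so we first introduce some terminology.

\begin{defin}
A fixed point $p$ of $F$ is \emph{double} if it is an isolated zero of $F-\Id$ of multiplicity two. A \emph{parabolic curve} at $p$ is an injectively immersed holomorphic disc which has $p$ in its boundary, is mapped into itself by $F$, and on which $F^n\to p$.
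\end{defin}

Parabolic curves were constructed by Hakim \cite{hak} for maps tangent to the identity, and by Abate \cite{ab} when $DF(p)$ is a Jordan block; see \cite{lo} for a recent survey. In many cases the points attracted to $p$ fill an open set, which is then often a Fatou-Bieberbach domain. This was shown by Weickert \cite{we} along a non-degenerate characteristic direction. Vivas \cite{vi} showed it along a degenerate one, where the convergence is only logarithmic. If the Jacobian of $F$ is one there can be no open basin, and by Poincar\'e recurrence the bounded orbits converging to $p$ have zero volume. We prove that they nevertheless have full dimension.

\begin{theorem}\label{local}
Let $F$ be an automorphism of $\CC^2$ with $\det DF\equiv1$ and with a double fixed point $p$. Let $V$ be a neighborhood of $p$.
\begin{itemize}
\item[(a)] For every $\theta<4$ there is a compact invariant set $Z\subset V$ with $\dim_HZ\geq\theta$, in which saddle periodic points are dense. Every automorphism close enough to $F$, uniformly on compact sets, also has such a set.
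\item[(b)] The set of points $q$ whose whole orbit lies in $V$, and such that $F^n(q)\to p$ both as $n\to+\infty$ and as $n\to-\infty$, has Hausdorff dimension four.
\end{itemize}
\end{theorem}

This answers the question above.

\begin{theorem}\label{main}
Let $F_{b,c}(x,y)=(y,y^2+c-bx)$. The Julia set of $F_{1,1}$ has Hausdorff dimension four, and $\dim_HJ(F_{b,c})\to4$ as $(b,c)\to(1,1)$. More generally, $\dim_HJ=4$ for every H\'enon map with Jacobian one such that some iterate has a double fixed point.
\end{theorem}

In the proof one looks for a coordinate in which the map is almost a translation and for a second one which is almost invariant. As Vivas did for her basin, one then measures the second coordinate \emph{from a parabolic curve}, so that all errors become proportional to the distance to that curve. The steps are:

\begin{enumerate}
\item We solve the differential equation that approximates $F$. This gives coordinates $(s,g)$ in which $F$ is close to $(s,g)\mapsto(s+1,g)$. Each level of $g$ is a flat torus with one puncture.

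\item We straighten the parabolic curves of $F$ and of $F^{-1}$ and find their Abel-Fatou coordinates. As in \cite{vi}, the curves extend to copies of $\CC$. From this we deduce that they are distinct, and we compute the gap between them.

\item We follow an orbit on a torus of size $N$. It moves along a straight line. When it comes within distance about $\log N$ of the puncture, the gap between the curves throws it onto another torus.

\item We show that the number of turns around the torus between two such encounters, and the time they take, can be prescribed freely among about $N^{4-3\e}$ possibilities.

\item We show that each return expands distances by at most about $N^{2-\e}$, in either time direction. This gives dimension at least $2(4-3\e)/(2-\e)$, up to an arbitrarily small loss.
\end{enumerate}

Several ingredients come from earlier work. The curves in Step 2 are obtained with Hakim's operator \cite{hak}, and the argument showing that they are distinct goes back to Ushiki \cite{us}. For the map $F_{1,1}$ the gap was studied in depth by Gelfreich and Sauzin \cite{ge-sa}. Trajectories of homogeneous vector fields were described as geodesics by Abate and Tovena \cite{ab-to}. Long passages of orbits near a parabolic point of a single map are also used in \cite{as-bo} and \cite{bo}. The return map of Step 3 is a complex version of the separatrix map of Zaslavsky and Filonenko \cite{za-fi}, and Step 4 is in the spirit of the anti-integrable limit of Aubry and Abramovici \cite{au-ab}.

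The major difference from these works is in Step 3. Orbits that go around the torus a bounded number of times offer only about $N$ choices, with expansion about $N$, and the same count gives dimension two. To reach four we control orbits that go around $N^{1-\e}$ times, in all rational directions at once. The power $\e$ can be taken as small as we like.

Sections 2 through 6 carry out the five steps in order.

\section{Elliptic coordinates}

From now on $F$ is as in Theorem \ref{local} and $p$ is the origin. We fix $0<\e<1/2$ and an integer $\nu\geq20/\e$. Constants may depend on $F$ and $\e$. Let
\[
X=y\,\partial_x+6x^2\,\partial_y .
\]

\begin{lemma}\label{normal}
There are local holomorphic coordinates $(x,y)$ at the origin and a holomorphic function $U$ with $U(0)=1$ such that
\[
F^{\pm1}=\exp(\pm UX)+O(|(x,y)|^\nu).
\]
\end{lemma}

\begin{proof}
Since the fixed point is multiple and the Jacobian is one, both eigenvalues of $DF(0)$ equal $1$. We have $DF(0)\neq\Id$, because otherwise the multiplicity would be at least four. So we may assume that $DF(0)$ is $(x,y)\mapsto(x+y,y)$. The multiplicity is two exactly when the coefficient of $x^2$ in the second component of $F$ is not zero. After a dilation this coefficient is $6$.

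Give weight $2$ to $x$ and weight $3$ to $y$, and let $F^*\varphi=\varphi\circ F$. The operator $F^*-\Id$ raises the weight of formal series, and its part that raises the weight by exactly one is $X$. Hence $\hat X=\log F^*$ is a well defined formal vector field, equal to $X$ plus terms of higher weight, and $F=\exp\hat X$. The coefficients of $\exp(t\hat X)$ are polynomials in $t$. Its Jacobian is one for $t\in\ZZ$, and therefore for all $t$. So
\[
\hat X=\hat H_y\partial_x-\hat H_x\partial_y,\qquad \hat H=\tfrac12y^2-2x^3+\text{terms of weight at least }7.
\]

Let $H$ be the Taylor polynomial of $\hat H$ of degree $\nu+1$. The time-one map of its Hamiltonian vector field agrees with $F$ up to order $\nu$. By the Morse lemma with a parameter, $H=\frac12\tilde y^2+h(x)$, where $\tilde y-y$ vanishes to second order and $h(x)=-2x^3+O(x^4)$. Write $h=-2\tilde x^3$ with $\tilde x=x+O(x^2)$. In the coordinates $(\tilde x,\tilde y)$ the Hamiltonian vector field is $UX$, where $U$ is the Jacobian of the change of coordinates.
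\end{proof}

We use these coordinates in the rest of the paper. Let $\wp(s,g)$ be the Weierstrass function with invariants $g_2=0$ and $g_3=g$. It is meromorphic in $(s,g)\in\CC^2$, and it satisfies $\wp_s^2=4\wp^3-g$ and $\wp(s,0)=s^{-2}$. Put
\[
P(s,g)=(\wp(s,g),\wp_s(s,g)).
\]
Then $s\mapsto P(s,g)$ is a trajectory of $X$ on which $4x^3-y^2=g$. Since $X$ vanishes only at the origin, $P$ is a local biholomorphism away from its poles. For $\lambda\neq0$ we have
\begin{equation}\label{homog}
P(\lambda s,\lambda^{-6}g)=\big(\lambda^{-2}\wp(s,g),\lambda^{-3}\wp_s(s,g)\big).
\end{equation}
Let $\Lambda$ be the period lattice for $g=1$. For $g=L^{-6}$, the poles and the periods of $P(\cdot,g)$ form the lattice $L\Lambda$.

\begin{proposition}\label{step}
Suppose that $|s|$ is large and that no pole of $P(\cdot,g)$ is closer to $s$ than $0$ is. Then $P(s,g)=O(|s|^{-2})$, and $F^{\pm1}(P(s,g))=P(s',g')$ with
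\begin{equation}\label{onestep}
s'=s\pm1+O(|s|^{-2}),\qquad g'=g+O(|s|^{-\nu}).
\end{equation}
\end{proposition}

\begin{proof}
The pairs $(s,g)$ with $|s|=1$ for which $0$ is a closest pole form a compact set, and $P$ is a local biholomorphism on a neighborhood of it. We rescale using \eqref{homog}. It follows that for $|\tilde s-s|\leq2$ we have $P(\tilde s,g)=O(|s|^{-2})$. It also follows that $P$ has a local inverse, with derivative $O(|s|^4)$, on a ball of radius $c|s|^{-3}$ centered at $P(\tilde s,g)$.

The flow of $UX$ preserves $g$ and moves $s$ with speed $U=1+O(|s|^{-2})$. So $\exp(\pm UX)$ sends $P(s,g)$ to $P(\tilde s,g)$ with $\tilde s=s\pm1+O(|s|^{-2})$. By Lemma \ref{normal}, the point $F^{\pm1}(P(s,g))$ is at distance $O(|s|^{-2\nu})$ from $P(\tilde s,g)$. Applying the local inverse we get \eqref{onestep}.
\end{proof}

Fix $\delta>0$ so small that, when $0<|s|$ and $|gs^6|<2\delta$, every non-zero period has modulus larger than $3|s|$. On this set $0$ is the closest pole and $P$ is injective. We use $(s,g)$ as coordinates there. On
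\[
\V=\{(s,g):\ |s|>R_0,\ |gs^6|<\delta\},
\]
with $R_0$ large, the quantities $s'$ and $g'$ in \eqref{onestep} are holomorphic functions of $(s,g)$.

\section{Invariant curves}

In this section we construct the two parabolic curves and compare them. We will use twice the following elementary case of the Earle-Hamilton theorem \cite{ea-ha}.

\begin{lemma}\label{fix}
Let $\T$ be a holomorphic map from the ball $\|z\|<\rho$ of a complex Banach space into the ball $\|z\|\leq\rho/4$. Then $\|D\T\|\leq1/3$ on the smaller ball, and $\T$ has a unique fixed point.
\end{lemma}

\begin{proof}
Apply the Cauchy estimate on discs of radius $3\rho/4$, and then the contraction principle.
\end{proof}

Let $S(R,\vartheta)=\{s:|\arg(s-R)|<\vartheta\}$, where $\pi/2<\vartheta\leq3\pi/4$. Suppose that $s_0\in S(R,\vartheta)$ and that $|s_{n+1}-s_n-1|\leq1/2$ for all $n$. Then $|\arg(s_n-s_0)|\leq\pi/6$ for $n\geq1$. Hence all the $s_n$ lie in $S(R,\vartheta)$, and $|s_n|\geq c(|s_0|+n)$. Therefore
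\begin{equation}\label{sum}
\sum_{n\geq0}|s_n|^{-k}=O(|s_0|^{1-k})\qquad\text{for each }k\geq2.
\end{equation}

\begin{proposition}\label{curves}
Let $S^+=S(R_1,2\pi/3)$ and $S^-=-S^+$, with $R_1$ large. There are holomorphic functions $\gamma^\pm=O(|s|^{1-\nu})$ on $S^\pm$ with the following property. If $s\in S^\pm$, $|gs^6|<\delta/2$, and $(s',g')$ is the image of $(s,g)$ under $F^{\pm1}$, then $s'\in S^\pm$ and
\begin{equation}\label{straight}
g'-\gamma^\pm(s')=\big(g-\gamma^\pm(s)\big)\big(1+O(|s|^{-2})\big).
\end{equation}
\end{proposition}

\begin{proof}
We treat $F$. The proof for $F^{-1}$ is the same after changing $s$ to $-s$. Write $g'=g+e(s,g)$. Let $R$ be large, and consider the holomorphic functions $\gamma$ on $S(R,3\pi/4)$ with norm $\sup|s^7\gamma(s)|<1$. Their graphs lie in $\V$. Given $\gamma$ and $s_0$, define inductively $s_{n+1}$ as the first coordinate of the image of $(s_n,\gamma(s_n))$, and put
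\[
\T\gamma(s_0)=-\sum_{n\geq0}e(s_n,\gamma(s_n)).
\]
The map $\T$ is holomorphic. By \eqref{onestep} and \eqref{sum} we have $|\T\gamma(s)|\leq C|s|^{1-\nu}$, so $\T\gamma$ has norm at most $1/4$ when $R$ is large. Let $\gamma^+$ be the fixed point given by Lemma \ref{fix}. It satisfies $\gamma^+(s_1)=\gamma^+(s_0)+e(s_0,\gamma^+(s_0))$, so its graph is invariant.

Take $R_1\geq2R$. On $S^+$ the Cauchy estimates give $(\gamma^+)'=O(|s|^{-\nu})$. For $|gs^6|<\delta/2$, the Cauchy estimates in the variable $g$ give
\[
\partial_gs'=O(|s|^4),\qquad\partial_gg'=1+O(|s|^{6-\nu}).
\]
So the derivative of $g'-\gamma^+(s')$ with respect to $g$ is $1+O(|s|^{-2})$. This function vanishes at $g=\gamma^+(s)$, and \eqref{straight} follows by integration.
\end{proof}

On the graph of $\gamma^+$ the map $F$ acts by $f(s)=s+1+O(|s|^{-2})$. By \eqref{sum}, the limit
\[
\phi(s)=\lim_{n\to\infty}\big(f^n(s)-n\big)=s+O(|s|^{-1})
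\]
exists on $S(R,3\pi/4)$ and satisfies $\phi\circ f=\phi+1$. This is the Abel-Fatou coordinate. On $S^+$ we have $\phi'=1+O(|s|^{-2})$, and two points $s,\tilde s$ of $S^+$ can be joined in $S^+$ by a path of length at most $2|s-\tilde s|$. So $\phi$ is injective on $S^+$ if $R_1$ is large. By Rouch\'e's theorem it has an inverse $\chi(t)=t+O(|t|^{-1})$ on some sector $S(R_2,7\pi/12)$.

We extend the curve using that $F$ is an automorphism. For $t\in\CC$ let
\[
\Pi^+(t)=F^{-n}\Big(P\big(\chi(t+n),\gamma^+(\chi(t+n))\big)\Big),\qquad n\text{ large}.
\]
This does not depend on $n$. The map $\Pi^+:\CC\to\CC^2$ is an injective immersion, it satisfies $\Pi^+(t+1)=F(\Pi^+(t))$, and it is bounded on $S(R_2,7\pi/12)$. In the same way $\gamma^-$ gives an injective immersion $\Pi^-:\CC\to\CC^2$ with $\Pi^-(t+1)=F(\Pi^-(t))$, which is bounded on $-S(R_2,7\pi/12)$.

The gap $D=\gamma^+-\gamma^-$ is defined on the upper component of $S^+\cap S^-$. This component contains the far part of every vertical half-strip.

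\begin{proposition}\label{distinct}
$D$ does not vanish identically.
\end{proposition}

\begin{proof}
Suppose that it does. Then $\Pi^+$ and $\Pi^-$ parametrize a common open piece of curve. Consider the space of all germs of smooth complex curves in $\CC^2$, with its usual topology. It is Hausdorff by the identity theorem, and its components are Riemann surfaces. The maps $\Pi^\pm$ define injective holomorphic maps from $\CC$ into one and the same component $\Sigma$.

The surface $\Sigma$ has a non-constant holomorphic map to $\CC^2$, so it is not compact. It receives a non-constant map from $\CC$, so its universal cover is $\CC$. The lifts of our two maps to the universal cover are injective entire functions, hence they are onto. So both maps are biholomorphisms from $\CC$ onto $\Sigma$, and $\Pi^-=\Pi^+\circ A$ with $A$ affine. Since $A$ commutes with $t\mapsto t+1$, it is a translation. Then $\Pi^+$ is bounded on two opposite sectors of opening larger than $\pi$, and their union has bounded complement. This contradicts Liouville's theorem.
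\end{proof}

\begin{proposition}\label{gap}
There are $c_0\neq0$ and an integer $\mu\geq1$ such that
\[
D(s)=c_0e^{2\pi i\mu s}(1+o(1))
\]
as $\Im s\to+\infty$ with $\Re s$ bounded.
\end{proposition}

\begin{proof}
We work in a half-strip of arbitrary fixed width, above a large height $R_3$. On the graph of $\gamma^+$ we have $g-\gamma^-(s)=D(s)$. So \eqref{straight} for $F^{-1}$ gives $D(f(s))=D(s)(1+O(|s|^{-2}))$. Therefore $E=D\circ\chi$ satisfies
\[
E(t+1)=e^{b(t)}E(t),
\]
where $b$ is holomorphic and $b(t)=O(|t|^{-2})$.

We remove $b$ by a formula of Abel-Plana type. For $\Im t>R_3+1$, let $C_t$ be the path that goes horizontally from $iR_3$ to $\Re t-\frac12+iR_3$ and then vertically upwards. Put
\[
\beta(t)=\int_{C_t}\frac{b(\zeta)\,d\zeta}{e^{2\pi i(\zeta-t)}-1}.
\]
The vertical part of the path can be shifted slightly without changing the integral, so $\beta$ is holomorphic. The paths $C_{t+1}$ and $C_t$ enclose the single pole $\zeta=t$, so $\beta(t+1)-\beta(t)=b(t)$. On $C_t$ the denominator has modulus at least $1$, and it tends to infinity when $\Im(t-\zeta)\to+\infty$. By dominated convergence $\beta(t)\to0$ as $\Im t\to+\infty$.

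Thus $Ee^{-\beta}$ has period one. It tends to $0$ as $\Im t\to+\infty$, and it is not identically zero by Proposition \ref{distinct}. So it is a non-zero power series in $e^{2\pi it}$ without constant term. We conclude using $\chi(t)=t+o(1)$.
\end{proof}

\section{The return map}

In this section we follow orbits on tori of size $N$, where $N$ is a large real number. We put $m=m(N)=\lfloor N^\e\rfloor$. Choose $s_*$ with $c_0e^{2\pi i\mu s_*}=1$, and let
\[
s_N=s_*+\frac{3i}{\pi\mu}\log N .
\]
By Proposition \ref{gap},
\begin{equation}\label{kick}
N^6D(s_N+\sigma)\to e^{2\pi i\mu\sigma}\qquad\text{locally uniformly in }\sigma\in\CC.
\end{equation}
We define an entry chart and an exit chart by
\[
E_N^-(\sigma,G)=P(s_N-m+\sigma,N^{-6}G),\qquad E_N^+(\sigma,G)=P(s_N+m+\sigma,N^{-6}G).
\]
On any fixed compact set of $\CC^2$ they are injective for $N$ large, because the arguments of $P$ lie in $\V$. In what follows $o(1)$ refers to $N\to\infty$, and it is uniform when the variables stay in a compact set.

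We first describe the passage close to the puncture.

\begin{proposition}\label{turn}
We have $F^{2m}\circ E_N^-=E_N^+\circ T_N$, where the holomorphic maps $T_N$ converge locally uniformly on $\CC^2$ to
\[
T(\sigma,G)=(\sigma,\,G-e^{2\pi i\mu\sigma}).
\]
The intermediate points of the orbit have norm $O((\log N)^{-2})$.
\end{proposition}

\begin{proof}
Let $(s^j,g^j)$, $0\leq j\leq2m$, be the orbit of $(s^0,g^0)=(s_N-m+\sigma,N^{-6}G)$. Put $w_\pm^j=g^j-\gamma^\pm(s^j)$ whenever this is defined. As long as the orbit stays in $\V$, \eqref{onestep} gives
\[
s^j=s^0+j+o(1),\qquad\sum_j|s^j|^{-2}=O(1/\log N).
\]
In particular $s^j\in S^-$ for $j\leq m$, and $s^j\in S^+$ for $j\geq m$.

Since $\gamma^-(s^0)=O(N^{-19})$, we have $N^6w_-^0=G+o(1)$. Suppose that $j<m$ and $w_-^j=O(N^{-6})$. Then $g^j(s^j)^6=o(1)$, because $|s^j|=O(N^\e)$ and $\gamma^-=O(|s|^{1-\nu})$. By \eqref{onestep} the same holds at the next point, so \eqref{straight} for $F^{-1}$ applies there. By induction the orbit stays in $\V$ up to time $m$, and $N^6w_-^m=G+o(1)$. Now \eqref{kick} gives
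\[
N^6w_+^m=N^6\big(w_-^m-D(s^m)\big)=G-e^{2\pi i\mu\sigma}+o(1).
\]
The same induction, with \eqref{straight} for $F$, shows that the orbit stays in $\V$ up to time $2m$ and that $N^6w_+^{2m}=N^6w_+^m+o(1)$. Finally $g^{2m}=w_+^{2m}+O(N^{-19})$. The bound on the norms follows from $|s^j|\geq c\log N$.
\end{proof}

Next we describe the long trip around the torus. Let $r>0$ be a small constant, to be fixed in the next section. For $i\in\{0,1\}$, let $\A_i(N)$ be the set of pairs $a=(\omega,n)$, where $\omega$ is a primitive vector of $\Lambda$, $n\in\NN$, and
\[
N^{1-\e}\leq|\omega|\leq2N^{1-\e},\qquad\Big|\frac{N\omega}{n}-2^i\Big|<r.
\]
In particular $n\asymp N^{2-\e}$. Primitive vectors have positive density in every sector. So there are at least $cN^{2-2\e}$ of them in this annulus with $|\arg\omega|<r/8$, and each of these admits at least $cN^{2-\e}$ values of $n$. Hence
\begin{equation}\label{count}
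\#\A_i(N)\geq cN^{4-3\e}.
\end{equation}
For $a=(\omega,n)$ and $z$ bounded we put
\[
g_a(z)=L^{-6},\qquad L=\frac{n+z}{\omega}.
\]
Thus $|L|\asymp N$, and on the level $g=g_a(z)$ there is a pole at $\omega L=n+z$.

\begin{proposition}\label{trip}
Let $a=(\omega,n)\in\A_i(N)$, let $|N'-N|\leq1$, and put $m'=m(N')$. Then
\[
F^{n-m-m'}\Big(E_N^+\big(\sigma,N^6g_a(z)\big)\Big)=E_{N'}^-\big(\sigma',(N')^6g_a(z')\big),
\]
where $(\sigma',z')$ depends holomorphically on $(\sigma,z)$ and
\begin{equation}\label{shear}
\sigma'=\sigma-z+o(1),\qquad z'=z+o(1),
\end{equation}
uniformly in $a$ and $N'$. The intermediate points of the orbit have norm $O(N^{-2\e})$.
\end{proposition}

\begin{proof}
Let $s^0=s_N+m+\sigma$. For $0\leq j\leq n-m-m'$, let $\rho_j$ be the distance from $s^0+j$ to $L\Lambda$.

\smallskip
\noindent\textsl{Claim}: $\rho_j\geq cN^\e$ and $\sum_j\rho_j^{-2}=O(N^{-\e}\log N)$.
\smallskip

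Since $\omega$ is primitive, $L\Lambda$ lies on the lines parallel to $\omega L$ at signed distances $lh$ from the origin, $l\in\ZZ$. Here
\[
h=\frac{\operatorname{area}(\CC/L\Lambda)}{|\omega L|}\asymp N^\e .
\]
On each line the lattice points are spaced by $|\omega L|$. The points $s^0+j$ lie within distance $O(\log N)$ of the segment $[0,\omega L]$. So they are at distance at least $|l|h/2$ from the $l$-th line when $l\neq0$. They are also at distance at least $m/2$ from the multiples of $\omega L$. This proves the first assertion.

The lattice point closest to $s^0+j$ is at distance $O(N)$ from it. So it lies on a line with $|l|=O(N^{1-\e})$, and on each such line only a bounded number of lattice points can occur. If points spaced by one along a line are all at distance at least $d\geq1$ from a given point, then the sum of the inverse squares of their distances to it is $O(1/d)$. Therefore
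\[
\sum_j\rho_j^{-2}\leq\frac Cm+\sum_{1\leq l\leq CN}\frac C{lh}=O(N^{-\e}\log N),
\]
and the claim is proved.

We now construct by induction numbers $s^j$ and $L^j$, starting from $s^0$ and $L^0=L$, such that the $j$-th point of the orbit is $P(s^j,(L^j)^{-6})$ and
\begin{equation}\label{induct}
|s^j-s^0-j|\leq1,\qquad|L^j-L|\leq N^{-5}.
\end{equation}
Let $\omega_jL^j$, with $\omega_j\in\Lambda$, be a pole closest to $s^j$. Then $|\omega_j|=O(N)$, and $\tilde s=s^j-\omega_jL^j$ satisfies $|\tilde s|\asymp\rho_j$ by \eqref{induct}. We apply Proposition \ref{step} at $(\tilde s,(L^j)^{-6})$. The coordinate $g$ changes by $O(N^{-\e\nu})=O(N^{-20})$. So its new value is $(L^{j+1})^{-6}$ with $L^{j+1}=L^j+O(N^{-13})$. Adding the period $\omega_jL^{j+1}$ to the new value of $\tilde s$, we obtain
\[
s^{j+1}=s^j+1+O(\rho_j^{-2})+O(N^{-12}).
\]
There are $O(N^2)$ steps. By the claim, the accumulated errors are
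\[
s^j-s^0-j=O(N^{-\e}\log N),\qquad L^j-L=O(N^{-11}).
\]
So \eqref{induct} persists. The $j$-th point has norm $O(\rho_j^{-2})=O(N^{-2\e})$.

Let $\hat s$ and $\hat L$ be the final values, and define $z'$ by $\omega\hat L=n+z'$. Then $z'=z+O(N^{-10})$. Since $s_{N'}-s_N=o(1)$, subtracting the period $\omega\hat L$ gives
\[
\hat s-\omega\hat L=s_{N'}-m'+\sigma-z+o(1).
\]
This is \eqref{shear}. The dependence on $(\sigma,z)$ is holomorphic because $E^-_{N'}$ and $g_a$ are injective on bounded sets.
\end{proof}

The limit maps in Propositions \ref{turn} and \ref{trip} are automorphisms of $\CC^2$. By the Cauchy estimates we get:

\begin{remark}\label{bilip}
On every fixed compact set, the maps $T_N$ and $(\sigma,z)\mapsto(\sigma',z')$ are bi-Lipschitz for $N$ large, with a constant that does not depend on $N$, $N'$ or $a$.
\end{remark}

\section{Orbits with a given itinerary}

We now put the passages and the trips together. Our orbits will alternate between the levels $G_0=1$ and $G_1=64$. Choose $\sigma_0$ and $\sigma_1$ with
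\[
e^{2\pi i\mu\sigma_i}=G_{1-i}-G_i .
\]
By Proposition \ref{turn} and Rouch\'e's theorem there is $\eta>0$ with the following property, for all large $N$. If $|G-G_{1-i}|<\eta$ and $|G'-G_i|<\eta$, there is a unique $\tau$ with
\begin{equation}\label{window}
|\tau-\sigma_i|<\frac1{10\mu}
\end{equation}
such that the second coordinate of $T_N(\tau,G)$ is $G'$. The map $(G,G')\mapsto(\tau,G)$ is holomorphic and injective. We fix $r$ so small that $\ell\mapsto\ell^6$ is bi-Lipschitz on the disc $|\ell-2^i|<2r$ and sends it into the disc $|G-G_i|<\eta$, for $i=0,1$.

\begin{defin}
A \emph{sequence of scales} is a sequence $(N_j)_{j\in\ZZ}$ with $N_j\geq N$ and $|N_{j+1}-N_j|\leq1$. An \emph{itinerary} is a sequence $\mathbf a=(a_j)_{j\in\ZZ}$ with $a_j=(\omega_j,n_j)\in\A_{i(j)}(N_j)$, where $i(j)\in\{0,1\}$ is the parity of $j$. The set of itineraries has the product topology.
\end{defin}

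We write $m_j=m(N_j)$. Let $\rho=4(|\sigma_0-\sigma_1|+1)$, and let $B$ be the ball of radius $\rho$ in the space of bounded sequences $(z_j,z_j')_{j\in\ZZ}$, with the supremum norm. Fix an itinerary and a point of $B$. For $N$ large, the numbers
\[
G=N_j^6\,g_{a_{j-1}}(z'_{j-1}),\qquad G'=N_j^6\,g_{a_j}(z_j)
\]
are within $\eta$ of $G_{1-i(j)}$ and of $G_{i(j)}$. Let $\tau_j$ be the corresponding solution of \eqref{window} at the scale $N_j$, and put
\[
p_j=E^-_{N_j}(\tau_j,G).
\]
The point $p_j$ depends only on $(z'_{j-1},z_j)$, and these two numbers are local holomorphic coordinates for it.

\begin{proposition}\label{coding}
Let $N$ be large. For every sequence of scales and every itinerary there is a unique point of $B$ such that
\begin{equation}\label{orbit}
F^{n_j+m_j-m_{j+1}}(p_j)=p_{j+1}\qquad\text{for all }j\in\ZZ.
\end{equation}
It has the following properties:
\begin{itemize}
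\item[(i)] $z_j$ and $z_j'$ are at distance less than $1/4$ from $\sigma_{i(j)}-\sigma_{i(j+1)}$;
\item[(ii)] the part of the orbit between $p_j$ and $p_{j+1}$ has norm $O((\log N_j)^{-2})$;
\item[(iii)] $p_0$ depends continuously on the itinerary;
\item[(iv)] if the scales are constant and the itinerary has an even period, then $p_0$ is periodic and has no multiplier of modulus one.
\end{itemize}
\end{proposition}

\begin{proof}
By the choice of $\tau_j$ and Proposition \ref{turn},
\[
F^{2m_j}(p_j)=E^+_{N_j}\big(\tau_j+o(1),\,N_j^6g_{a_j}(z_j)\big).
\]
Then Proposition \ref{trip} gives
\[
F^{n_j+m_j-m_{j+1}}(p_j)=E^-_{N_{j+1}}\big(\tau_j-z_j+e_j,\ N_{j+1}^6g_{a_j}(z_j+e_j')\big),
\]
where $e_j$ and $e_j'$ are holomorphic functions of $(z'_{j-1},z_j)$ which are uniformly $o(1)$. So \eqref{orbit} is equivalent to
\[
\tau_{j+1}=\tau_j-z_j+e_j,\qquad z_j'=z_j+e_j'.
\]
These equations say that our sequence is a fixed point of the holomorphic map $\T$ whose $j$-th component is
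\[
\big(\tau_j-\tau_{j+1}+e_j,\ \ \tau_j-\tau_{j+1}+e_j+e_j'\big).
\]
By \eqref{window}, both entries are at distance less than $1/4$ from $\sigma_{i(j)}-\sigma_{i(j+1)}$. So $\T$ maps $B$ into the ball of radius $\rho/4$. Lemma \ref{fix} gives existence, uniqueness and (i). Part (ii) follows from Propositions \ref{turn} and \ref{trip}.

The fixed point is the limit of the iterates $\T^k(0)$, at a rate that does not depend on the itinerary. Each component of $\T^k(0)$ depends on finitely many symbols only. This proves (iii).

In the situation of (iv), uniqueness shows that the sequence $(p_j)$ is periodic. Suppose that $p_0$ has a multiplier of modulus one. Transporting an eigenvector along the orbit, we get a bounded non-zero sequence of tangent vectors at the points $p_j$ which satisfies the linearization of \eqref{orbit}. In the coordinates $(z'_{j-1},z_j)$ it is a bounded non-zero sequence fixed by $D\T$. This is impossible because $\|D\T\|\leq1/3$.
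\end{proof}

\section{Hausdorff dimension}

It remains to show that different itineraries give points which are not too close. Fix a sequence of scales and put $\lambda_j=N_j^{2-\e}$. Let $\mathbf a$ and $\tilde{\mathbf a}$ be two itineraries, with points $p_j$ and $\tilde p_j$. Let $d_j$ be the distance between $p_j$ and $\tilde p_j$ in the coordinates $(\sigma,G)$ of the chart $E^-_{N_j}$.

\begin{lemma}\label{separate}
There is a constant $C_*$, independent of $N$, such that for $N$ large:
\begin{itemize}
\item[(i)] if $d_j\leq(C_*\lambda_j)^{-1}$, then $a_j=\tilde a_j$ and $d_{j+1}\leq C_*\lambda_jd_j$;
\item[(ii)] if $d_{j+1}\leq(C_*\lambda_j)^{-1}$, then $a_j=\tilde a_j$ and $d_j\leq C_*\lambda_jd_{j+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
We prove (i). Write $a_j=(\omega,n)$ and $\tilde a_j=(\tilde\omega,\tilde n)$, and let
\[
L=\frac{n+z_j}{\omega},\qquad\tilde L=\frac{\tilde n+\tilde z_j}{\tilde\omega}.
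\]
By Remark \ref{bilip}, the points $F^{2m_j}(p_j)$ and $F^{2m_j}(\tilde p_j)$ are at distance $O(d_j)$ in the exit chart. Their second coordinates are $(N_j/L)^6$ and $(N_j/\tilde L)^6$. By the choice of $r$ we get $|L-\tilde L|=O(N_jd_j)$. Hence
\begin{equation}\label{close}
|\tilde\omega L-\tilde n-\tilde z_j|\leq C\lambda_jd_j\leq\tfrac14,
\end{equation}
provided that $C_*\geq4C$.

So both $\omega L$ and $\tilde\omega L$ have modulus $O(\lambda_j)$ and bounded imaginary part. It follows that
\[
|L|^2\,|\Im(\bar\omega\tilde\omega)|=O(\lambda_j)=o(N_j^2).
\]
But $\Im(\bar\omega\tilde\omega)$ is an integer multiple of the area of $\CC/\Lambda$, so it is zero. The two vectors are primitive and have positive real part, hence $\omega=\tilde\omega$. Now \eqref{close} reads
\[
|(n-\tilde n)+(z_j-\tilde z_j)|\leq C\lambda_jd_j\leq\tfrac14 .
\]
By Proposition \ref{coding}(i) we have $|z_j-\tilde z_j|<1/2$. Therefore $n=\tilde n$ and $|z_j-\tilde z_j|\leq C\lambda_jd_j$.

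Both orbits now make the same trip. By Remark \ref{bilip}, the pairs $(\tau_{j+1},z_j')$ and $(\tilde\tau_{j+1},\tilde z_j')$ differ by $O(\lambda_jd_j)$. The function $N_{j+1}^6g_{a_j}$ has bounded derivative, so $d_{j+1}=O(\lambda_jd_j)$. This proves (i) for a suitable $C_*$.

For (ii), the second coordinates of $p_{j+1}$ and $\tilde p_{j+1}$ in the entry chart differ by at most $d_{j+1}$. We repeat the argument with $z_j'$ and $\tilde z_j'$ in place of $z_j$ and $\tilde z_j$. It gives $a_j=\tilde a_j$ and $|z_j'-\tilde z_j'|=O(\lambda_jd_{j+1})$. We then apply Remark \ref{bilip} to the inverse of the trip and to the inverse of $T_{N_j}$.
\end{proof}

In particular the map $\mathbf a\mapsto p_0$ is injective. We use it for two sequences of scales:
\begin{equation}\label{scales}
N_j=N\qquad\text{and}\qquad N_j=N+|j+\tfrac12|.
\end{equation}

\begin{proposition}\label{dimension}
Let $N$ be large. For each of the two sequences \eqref{scales}, the set of all the points $p_0$ has Hausdorff dimension at least $4-2\e$.
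\end{proposition}

\begin{proof}
Choose the symbols $a_j$ independently and uniformly. This defines a probability measure on the itineraries, which we push forward to the chart $E^-_{N_0}$ by $\mathbf a\mapsto p_0$. Put
\[
r_k=\prod_{j=0}^{k-1}(C_*\lambda_j)^{-1}.
\]
In both cases $N_{-1-j}=N_j$. So if $d_0\leq r_k$, then Lemma \ref{separate} shows by induction that $a_j=\tilde a_j$ for $-k\leq j<k$. By \eqref{count}, a Borel set of diameter at most $r_k$ therefore has measure at most
\[
\prod_{j=0}^{k-1}\big(cN_j^{4-3\e}\big)^{-2}.
\]
Choose $\theta$ with
\[
4-2\e<\theta<\frac{2(4-3\e)}{2-\e}=4-\frac{2\e}{2-\e}.
\]
For $N$ large the product above is at most $r_k^\theta$. Moreover $\log r_{k+1}/\log r_k\to1$, since $N\leq N_k\leq N+k+1$. Hence every Borel set $A$ of sufficiently small diameter has measure at most $(\operatorname{diam}A)^{4-2\e}$. The mass distribution principle gives the result.
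\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By Proposition \ref{coding}(ii), all the orbits we have constructed lie in $V$ when $N$ is large.

(b) Take the second sequence in \eqref{scales}. Then $N_j\to\infty$ as $j\to\pm\infty$, so the orbits converge to the origin in both time directions. By Proposition \ref{dimension}, the set in the statement has dimension at least $4-2\e$. This set does not depend on $\e$, which is arbitrary.

(a) Choose $\e$ with $4-2\e\geq\theta$, and take constant scales. By uniqueness in Proposition \ref{coding}, the iterate $F^{n_0+n_1}$ sends the point $p_0$ of an itinerary to the point $p_0$ of the itinerary shifted by two places. There are finitely many symbols, so the union $Z$ of all the orbits is compact and invariant. It has dimension at least $\theta$ by Proposition \ref{dimension}.

The periodic itineraries are dense, and the space of itineraries has no isolated points. The coding is continuous and injective. So the corresponding periodic points are dense in $Z$, and each of them is a limit of other periodic points. Such a point is neither attracting nor repelling. By Proposition \ref{coding}(iv) it is a saddle.

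Finally, keep $N$ and the charts $E_N^\pm$ fixed, and replace $F$ by a nearby automorphism. Sections 5 and 6 use only two facts about the dynamics. The first is that, on a fixed large ball, the maps of Propositions \ref{turn} and \ref{trip} are defined and differ from their limits by less than a fixed small constant. The second is that the intermediate points lie in $V$. These are finitely many open conditions on finitely many iterates. So they hold for all automorphisms close enough to $F$, and the same construction applies to them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The Julia set of a H\'enon map is closed, contains the saddle periodic points, and is also the Julia set of every iterate. So it contains the sets $Z$ of Theorem \ref{local}(a), applied to an iterate with a double fixed point. This proves the last assertion.

The map $F_{1,1}$ has Jacobian one. Its fixed points are given by $x=y$ and $(y-1)^2=0$, so $(1,1)$ is a double fixed point. Hence $\dim_HJ(F_{1,1})=4$. The assertion about $F_{b,c}$ follows from the last sentence of Theorem \ref{local}(a).
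\end{proof}

\begin{remark}
None of this is visible in the real plane. Along an orbit of $F_{1,1}$ we have $y_{n+1}-2y_n+y_{n-1}=(y_n-1)^2$. A bounded convex sequence indexed by $\ZZ$ is constant, so the only bounded real orbit is the fixed point. We do not know whether $J(F_{1,1})$ has positive volume.
\end{remark}

\end{document}
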